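\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cW{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\spr}{sp}

\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{af}{Claim}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
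\theoremstyle{remark}
\newtheorem{obs}[teo]{Remark}

\title[Entropy increase versus domination]{Entropy increase \emph{versus} domination:\\ the entropy conjecture on an open and dense set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Shub's entropy conjecture holds on an open and dense set of $C^1$ diffeomorphisms of any closed manifold. We also prove that wherever the topological entropy is locally constant and positive, it is attained by a measure whose support has a dominated splitting. Both facts come from a dichotomy for ergodic measures of positive entropy of $C^2$ diffeomorphisms: either the unstable Oseledets bundle dominates its complement, or a $C^1$-small perturbation has a horseshoe with \emph{strictly larger} entropy. The extra entropy is produced by folding unstable disks along a section of the dynamics.
\end{abstract}

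\maketitle

\section{Introduction}

The \emph{topological entropy} $\htop(f)$ is the exponential growth rate of the number of distinguishable orbits of a map $f$. A basic problem is to decide how much of it is forced by topology. Here $f$ is a diffeomorphism of a closed manifold $M$ of dimension $d$, and $\spr(f_*)$ is the spectral radius of its action on $H_*(M,\RR)$. In 1974 Shub \cite{Sh} proposed the following answer.
\bigskip

\noindent
{\bf Entropy conjecture.} \emph{For $f\in\Diff^1(M)$ one has $\htop(f)\geq\log\spr(f_*)$.}
\bigskip

The inequality holds when $d\leq 3$ \cite{Man}, when $f$ is $C^\infty$ \cite{Y}, and for an open and dense set of homeomorphisms when $d\neq4$ \cite{PPSS}. In the $C^1$ category it was proved for partially hyperbolic diffeomorphisms with one-dimensional center \cite{SX}, and then for all diffeomorphisms away from homoclinic tangencies \cite{LVY}. That open set is not dense when $d\geq3$ (see \cite{BD}). In the other direction, a recent preprint \cite{O} gives a non-invertible $C^1$ map for which the inequality fails.

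We prove the $C^1$ analogue of the theorem of \cite{PPSS}, in every dimension.

\begin{teoA}
On any closed manifold $M$, the inequality $\htop(f)\geq\log\spr(f_*)$ holds for all $f$ in an open and dense subset of $\Diff^1(M)$.
\end{teoA}

The main difficulty is openness. Approximating the entropy by horseshoes loses some $\eps$, and letting $\eps\to0$ only leads to a residual set. This loss matters on the open sets where smooth diffeomorphisms have entropy \emph{equal} to $\log\spr(f_*)$. One therefore has to understand why the entropy can be locally constant.

This second problem has its own history. Local constancy holds for structurally stable systems, for some partially hyperbolic ones \cite{HSX}, and for some that only have a dominated splitting \cite{BF}. Buzzi, Crovisier and Fisher \cite{BCF} study it as a weak form of stability. We show that it always comes with domination. It also forces the existence of a measure of maximal entropy, which general $C^1$ diffeomorphisms may lack.

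\begin{teoB}
Let $\cU\subset\Diff^1(M)$ be an open set on which $\htop$ is constant and positive. Then every $f\in\cU$ has an ergodic measure of maximal entropy whose support has a dominated splitting.
\end{teoB}

Both theorems follow from a statement about a single measure. Let $\mu$ be an ergodic measure of $f$ with entropy $h_\mu(f)>0$. For almost every $x$, write $T_xM=E_x\oplus F_x$, where $F_x$ is the sum of the Oseledets spaces with positive exponent and $E_x$ is the sum of the others. We call $\mu$ \emph{$N$-dominated} if, almost everywhere,
$$|Df^N u|\leq\tfrac12|Df^N v|\quad\text{for all unit vectors } u\in E_x,\ v\in F_x.$$
Zero exponents are allowed.

\begin{teoC}
For every $f_0\in\Diff^1(M)$ and every neighborhood $\cU$ of $f_0$ there are $N\geq1$ and a neighborhood $\cV$ of $f_0$ with the following property. If $f\in\cV$ is $C^2$ and $\mu$ is an ergodic measure of $f$ with positive entropy, then:
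\begin{itemize}
\item either $\mu$ is $N$-dominated,
\item or some $g\in\cU$ has a horseshoe $K$ with $\htop(g|_K)>h_\mu(f)$.
\end{itemize}
\end{teoC}

\begin{obs}\label{r.intro}
(a) Take $f_0=f$. If a $C^2$ diffeomorphism with positive entropy is a local maximum of $\htop$ in $\Diff^1(M)$, then \emph{all} its ergodic measures of maximal entropy are $N$-dominated, with a common $N$.
\smallskip

\noindent
(b) In Theorem A one can replace $\log\spr(f_*)$ by the infimum of $\htop$ over the $C^\infty$ diffeomorphisms isotopic to $f$.
\end{obs}

The closest earlier results are in \cite{BCF}, which builds on a construction of Newhouse \cite{N1}. There, horseshoes whose entropy reaches the bound in Ruelle's inequality are created near a periodic orbit with no dominated splitting of any index. It follows that the entropy is nowhere locally constant among conservative diffeomorphisms that robustly have no dominated splitting. When some bundles are dominated, that construction only uses the exponents of a non-dominated bundle, and the horseshoe may have much less entropy than $\mu$. Theorem C needs domination to fail at a single index, and adds new entropy to that of $\mu$. It can be compared with the theorem of Bochi and Viana \cite{BV}, where a lack of domination is used to decrease Lyapunov exponents.

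On surfaces, domination can be upgraded by means of \cite{PS}. This gives a version of the stability conjecture for the entropy.

\begin{corD}
Let $M$ be a surface and let $\htop$ be equal to a constant $s>0$ on an open set $\cU\subset\Diff^1(M)$. Then every diffeomorphism in an open and dense subset of $\cU$ has a uniformly hyperbolic set of entropy $s$.
\end{corD}

\subsection{Method and some questions}

The central device has an analogue in the work of Crovisier and Potrie \cite[\S8]{CP} on robust transitivity. They observe that a transversally Cantor lamination has a global section whose boundary avoids it, and that unstable disks attached to this section cover one another after a long return. A property obtained along these disks then spreads to the whole lamination. Our sections play a similar role, though we use none of the theorems of \cite{CP}.

In our case the Cantor set is a horseshoe carrying almost all the entropy of $\mu$, and the section is placed where domination fails. The section is open and closed, so one can perturb near it without touching the rest of the horseshoe. We insert rapidly oscillating shears, after which each unstable disk covers \emph{two} disks at the next return, whatever its position. (The standard map creates orbits in the same way in the anti-integrable limit \cite{AA}.) Every visit to the section then doubles the number of orbits. The frequency of the visits is bounded from below independently of the entropy lost in building the horseshoe, so the gain exceeds the loss.

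Our perturbations do not preserve volume, and they say nothing about the value of a locally constant entropy.

\begin{quest}
Do Theorems A, B and C hold among volume-preserving or symplectic diffeomorphisms?
\end{quest}

\begin{quest}
If $\htop=s$ on a non-empty open subset of $\Diff^1(M)$, is $e^s$ an algebraic integer?
\end{quest}

\subsection*{Organization of the paper}
Classical results are collected in \S\ref{s.prelim}. In \S\ref{s.dom} we show that uniformly dominated measures do not lose entropy in the limit. In \S\ref{s.folds} we turn a lack of domination into folds. The two perturbation results, Theorem \ref{t.section} and Proposition \ref{p.doubling}, are stated in \S\ref{s.sections}, and the main theorems are deduced in \S\ref{s.main}. The perturbation results are proved in \S\ref{s.doubling} and \S\ref{s.construction}.

\section{Preliminaries}\label{s.prelim}

\subsection{Notations}
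We fix a Riemannian metric and identify tangent spaces at nearby points by parallel transport. For a linear isomorphism $A$ we put $m(A)=\|A^{-1}\|^{-1}$. Neighborhoods of diffeomorphisms are open and refer to the $C^1$ topology. A $C^1$ map $\psi\colon M\to M$ is \emph{$\sigma$-small} if $d(\psi(x),x)<\sigma$ and $\|D\psi(x)-\Id\|<\sigma$ for all $x$. The letter $L\geq3$ denotes a Lipschitz constant for the diffeomorphisms under consideration and their inverses.

A \emph{horseshoe} is a hyperbolic set on which the dynamics is conjugate to a transitive subshift of finite type with positive entropy. Hyperbolic sets persist under $C^1$ perturbations, with the same entropy \cite{KH}. A non-trivial invariant splitting is \emph{dominated} if it satisfies the inequality of the introduction for some $N$. For fixed $N$ this property passes to closures and to limits of diffeomorphisms. A dominated splitting is determined by the dimensions of its bundles. See \cite[Appendix B]{BDV}.

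Let $\mu$ be ergodic with positive entropy. By Ruelle's inequality for $f$ and $f^{-1}$, both $E$ and $F$ are non-trivial. A point is \emph{regular} if it lies in the invariant full measure set where the Oseledets theorem holds with the exponents of $\mu$. Its \emph{frame} is the triple $(x,E_x,F_x)$. The frame of a point $y$ in a horseshoe is $(y,E^s_y,E^u_y)$. We fix a metric on the compact space of triples formed by a point and two tangent subspaces. Let $\Pi_x$ be the projection onto $F_x$ along $E_x$, and
$$D_k(x)=\|Df^k|_{E_x}\|\,/\,m(Df^k|_{F_x}).$$
Thus $\mu$ is $N$-dominated when $D_N\leq1/2$ almost everywhere.

\subsection{Entropy}\label{ss.entropy}
Let $B_n(x,\alpha)$ be the set of points $y$ with $d(f^kx,f^ky)<\alpha$ for $0\leq k<n$. Besides the variational principle we use the following theorems.
\begin{itemize}
\item (Yomdin \cite{Y}.) If $f$ is $C^\infty$, then $\htop(f)\geq\log\spr(f_*)$.
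\item (Newhouse \cite{N2}.) If $f$ is $C^\infty$, it has an ergodic measure of maximal entropy.
\item (Brin--Katok \cite{BK}.) If $\mu$ is ergodic, then for almost every $x$ the lower and upper limits in $n$ of $-\frac1n\log\mu(B_n(x,\alpha))$ both increase to $h_\mu(f)$ as $\alpha\to0$.
\item (Ledrappier--Young \cite[Lemma 3.1.1, Corollary 5.3]{LY}.) If $f$ is $C^2$ and $\mu$ is ergodic with positive entropy, there is a measurable partition $\cA$ such that $f^{-1}\cA$ refines $\cA$, almost every atom $\cA(x)$ lies in the Pesin unstable manifold $W^u(x)$, and $H_\mu(f^{-1}\cA\,|\,\cA)=h_\mu(f)$.
\end{itemize}

\subsection{Recurrence}
Positive entropy prevents exponentially close returns. Estimates of this kind are classical; we prove the one we need.

\begin{lema}\label{l.separation}
Let $\mu$ be ergodic with $h=h_\mu(f)>0$, and let $\gamma>0$. For almost every $x$ and all large $n$, one has $d(f^ix,f^jx)\geq e^{-\gamma n}$ for $0\leq i<j\leq n$.
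\end{lema}

\begin{proof}
Put $c=\min\{1,\gamma/(2\log L)\}$ and take $\beta>0$ with $h+\beta<(1+c)(h-\beta)$. By Brin--Katok there are sets $S$ of measure arbitrarily close to $1$, each with some $\alpha>0$, such that uniformly for $x\in S$ and large $k$,
$$\mu(B_k(x,\alpha))\geq e^{-(h+\beta)k},\qquad \mu(B_k(x,3\alpha))\leq e^{-(h-\beta)k}.$$
Let $R_k=\{x\in S: d(x,f^kx)\leq e^{-\gamma k}\}$. Take a maximal family of points $x_i\in R_k$ with disjoint balls $B_k(x_i,\alpha)$. It has at most $e^{(h+\beta)k}$ elements. Each $x\in R_k$ lies in some $B_k(x_i,2\alpha)$, and for $0\leq t<ck$ and large $k$,
$$d(f^{k+t}x,f^{k+t}x_i)<2\alpha+2L^te^{-\gamma k}<3\alpha.$$
Hence $\mu(R_k)\leq e^{(h+\beta)k}e^{-(h-\beta)(1+c)k}$, which is summable. By Borel--Cantelli, $d(x,f^kx)>e^{-\gamma k}$ for almost every $x$ and all large $k$.

Apply this with $\gamma/3$. Since almost no point is periodic, there is $b>0$ such that the set $W=\{x: d(x,f^kx)\geq be^{-\gamma k/3}\text{ for all }k\geq1\}$ has positive measure. By the ergodic theorem, for almost every $x$ and large $n$, each interval $[i,i+\gamma n/(3\log L)]$ with $0\leq i\leq n$ contains a time $i'$ with $f^{i'}x\in W$. For $i<j\leq n$ this gives
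$$d(f^ix,f^jx)\geq L^{i-i'}\,d(f^{i'}x,f^{i'+j-i}x)\geq be^{-2\gamma n/3}\geq e^{-\gamma n}.\qedhere$$
\end{proof}

\section{Dominated measures}\label{s.dom}

As in \cite{LVY}, we pass from smooth to $C^1$ diffeomorphisms by upper semicontinuity. In our setting a single dominated splitting is enough.

\begin{prop}\label{p.usc}
Let $g_j$ be $C^2$ diffeomorphisms converging to $f$ in $\Diff^1(M)$. Let $\mu_j$ be $N$-dominated ergodic measures of $g_j$ with positive entropy, with $N$ independent of $j$. If $\mu_j\to\mu$, then $h_\mu(f)\geq\limsup h_{\mu_j}(g_j)$ and the support of $\mu$ has a dominated splitting.
\end{prop}

\begin{proof}
The last assertion holds because $N$-domination passes to limits. For the first, we find $\eps>0$ such that
\begin{equation}\label{e.generator}
h_{\mu_j}(g_j)=h_{\mu_j}(g_j,\cP)
\end{equation}
for all $j$ and all finite partitions $\cP$ of diameter less than $\eps$. This suffices: if moreover $\mu(\partial\cP)=0$, then $h_\mu(f,\cP)\geq\limsup h_{\mu_j}(g_j,\cP)$.

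Write $g=g_j$ and $\nu=\mu_j$. By domination, either
\begin{equation}\label{e.expansion}
\int\log m(Dg^N|_F)\,d\nu\geq\tfrac12\log2,
\end{equation}
or $\int\log\|Dg^N|_E\|\,d\nu\leq-\frac12\log2$. In the second case all exponents along $E$ are negative. Then $\nu$ is $N$-dominated for $g^{-1}$, with $E$ and $F$ exchanged, and \eqref{e.expansion} holds for $g^{-1}$. Since \eqref{e.generator} is unchanged by inversion, we may assume \eqref{e.expansion}.

\begin{af}
There is $\eps>0$, independent of $j$, such that for $\nu$-almost every $x$, the only $y\in W^u(x)$ with $d(g^kx,g^ky)<\eps$ for all $k\in\ZZ$ is $x$ itself.
\end{af}

Suppose $y\neq x$. The Birkhoff averages of $\log m(Dg^N|_F)$ under $g^N$ at the points $x,\dots,g^{N-1}x$ have mean at least $\frac12\log2$. Replacing $x,y$ by iterates, we assume that the average at $x$ is at least $\frac12\log2$. Put $x_k=g^{kN}x$ and $w_k=\exp_{x_k}^{-1}(g^{kN}y)=w_k^E+w_k^F$.

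Domination bounds the angle between $E$ and $F$ from below in terms of $N$ and $L$. The maps $Dg_j^{\pm N}$ are equicontinuous, so $|w_{k+1}-Dg^Nw_k|/|w_k|$ tends to $0$ with $\eps$, uniformly in $j$. For small $\eps$, the inequality $|w_k^E|\leq|w_k^F|$ therefore implies
$$|w_{k+1}^E|\leq|w_{k+1}^F|\quad\text{and}\quad|w_{k+1}^F|\geq\tfrac9{10}\,m(Dg^N|_{F_{x_k}})\,|w_k^F|.$$
The inequality $|w_k^E|\leq|w_k^F|$ does hold for some $k<0$. Indeed, as $k\to-\infty$ the point $x_k$ returns infinitely often to a Pesin block. At late returns $g^{kN}y$ lies in the local unstable manifold of $x_k$, and $w_k\to0$. Over a block these manifolds form a $C^1$-compact family of disks tangent to $F$ at their centers \cite{BP}. Since $\frac9{10}\sqrt2>1$, we conclude that $|w_k^F|\to\infty$ as $k\to+\infty$. This contradiction proves the claim.

Take $\cA$ as in \S\ref{ss.entropy} and write $\cP_a^b=\bigvee_{k=a}^bg^{-k}\cP$. By the chain rule for conditional entropy, for all $n,l\geq1$,
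$$n\,h_\nu(g)=H_\nu(g^{-n}\cA\,|\,\cA)\leq H_\nu(\cP_{-l}^{n+l})+n\,H_\nu(g^{-1}\cA\,|\,\cA\vee\cP_{-l}^{l}).$$
Divide by $n$, let $n\to\infty$, and then let $l\to\infty$. The last conditional entropy is finite. It tends to $0$, because $\cA\vee\cP_{-\infty}^{\infty}$ is the partition into points by the claim. This gives \eqref{e.generator}.
\end{proof}

\section{Folds}\label{s.folds}

In this section $\mu$ is an ergodic measure of $f$ with positive entropy.

\subsection{Definition}
A fold is a pair of periodic shears after which $F$ crosses $E$ twice, whatever their phases. The second shear may be large, provided that it can be spread over several iterates.

\begin{defi}\label{d.fold}
A \emph{$\sigma$-fold} at a regular point $x$ consists of vectors $v_1,v_2\in T_xM$, linear forms $\xi_1,\xi_2$ on $T_xM$ with $\xi_2(v_2)=0$, and numbers $q_1,\dots,q_\ell\geq0$ with sum $1$, with the following properties.
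\begin{enumerate}
\item $|v_1||\xi_1|<\sigma$, and $q_k\,|Df^kv_2|\,|\xi_2\circ Df^{-k}|<\sigma$ for $1\leq k\leq\ell$.
\item For each \emph{phase} $a=(a_1,a_2)\in(\RR/2\pi\ZZ)^2$, put
$$\Psi_a=S_2\circ S_1,\qquad S_i(w)=w+\sin(\xi_i(w)+a_i)\,v_i.$$
Then $\Pi_x\circ\Psi_a\colon F_x\to F_x$ has at least two non-degenerate zeros.
\end{enumerate}
\end{defi}

Conjugating by a translation only changes the phase:
\begin{equation}\label{e.phase}
\Psi_a(p+w)=p+\Psi_{a'}(w),\qquad a'=a+(\xi_1(p),\xi_2(p)).
\end{equation}

\subsection{A criterion for the existence of folds}

\begin{lema}\label{l.zeros}
Let $\varphi(t)$ be either $\sin(t+a_1)$ or $\sin(20\sin(t+a_1)+a_2)$. If $v\in F_x$ and $\xi(v)=20$, then the map $w\mapsto w+\varphi(\xi(w))v$ of $F_x$ has at least two non-degenerate zeros.
\end{lema}

\begin{proof}
Any interval of length $10$ contains two intervals of the form $[j\pi-\frac\pi6,j\pi+\frac\pi6]$. On these the sine runs between $-\frac12$ and $\frac12$, and $|\cos|>\frac12$. Using this once in the first case and twice in the second, we find two disjoint intervals in $[-5,5]$ on which $\varphi$ runs between $-\frac12$ and $\frac12$ and $|\varphi'|>\frac12$. Each contains a zero $t$ of $t+20\varphi(t)$. The map vanishes at $tv/20$, with Jacobian $1+20\varphi'(t)\neq0$.
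\end{proof}

The next proof is a variant of the case analysis of Ma\~n\'e and Bochi--Viana (see \cite{BV}), with shears in place of rotations.

\begin{prop}\label{p.fold}
For each $\sigma\in(0,1)$ there is $N\geq1$, depending only on $\sigma$, such that either $\mu$ is $N$-dominated or there is a $\sigma$-fold at each point of a set of positive measure.
\end{prop}

\begin{proof}
Put $A=20/\sigma$, $H=4A^4$ and
$$\Sigma_\ell(x)=\sum_{k=1}^\ell\frac{D_\ell(x)}{D_{\ell-k}(f^kx)}.$$

\noindent\emph{First case: $\|\Pi_x\|>A$ on a set of positive measure.} At such a point take a unit vector $v_1$ with $|\Pi_xv_1|>A$, and a form $\xi_1$ with $\xi_1(\Pi_xv_1)=20$ and $|\xi_1|<\sigma$. Put $v_2=0$, $\xi_2=0$ and $\ell=1$. This is a $\sigma$-fold by Lemma \ref{l.zeros}.
\smallskip

From now on $\|\Pi\|\leq A$ and $\|\Id-\Pi\|\leq2A$ along almost every orbit.
\smallskip

\noindent\emph{Second case: $\Sigma_\ell>H$ on a set of positive measure, for some $\ell$.} Let $x$ be a typical point of this set. Take unit vectors $e\in E_x$ and $u\in F_x$ with $|Df^\ell e|=\|Df^\ell|_{E_x}\|$ and $|Df^\ell u|=m(Df^\ell|_{F_x})$. Define
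$$u^*(w)=\langle u,\Pi_xw\rangle,\qquad e^*(w)=\frac{\langle Df^\ell e,\,Df^\ell(w-\Pi_xw)\rangle}{|Df^\ell e|^2}.$$
Then $u^*$ vanishes on $E_x$, $e^*$ vanishes on $F_x$, $u^*(u)=e^*(e)=1$ and $|u^*|\leq A$. For $1\leq k\leq\ell$,
$$|Df^ku|\leq\frac{m(Df^\ell|_{F_x})}{m(Df^{\ell-k}|_{F_{f^kx}})},\qquad
|e^*\circ Df^{-k}|\leq2A\,\frac{\|Df^{\ell-k}|_{E_{f^kx}}\|}{\|Df^\ell|_{E_x}\|}.$$
The product of these bounds is $2A\,D_{\ell-k}(f^kx)/D_\ell(x)$. Set
$$v_1=\frac{\sigma}{2A}e,\quad\xi_1=u^*,\quad v_2=20u,\quad\xi_2=\frac{40A}{\sigma}e^*,\quad q_k=\frac{D_\ell(x)}{D_{\ell-k}(f^kx)\,\Sigma_\ell(x)}.$$
Then $|v_1||\xi_1|\leq\sigma/2$ and $q_k|Df^kv_2||\xi_2\circ Df^{-k}|\leq1600A^2/(\sigma\Sigma_\ell(x))<\sigma$. Since $\xi_2(v_1)=20$, for $w\in F_x$ we have
$$\Pi_x\Psi_a(w)=w+\sin\big(20\sin(\xi_1(w)+a_1)+a_2\big)v_2.$$
As $\xi_1(v_2)=20$, Lemma \ref{l.zeros} shows that this is a $\sigma$-fold.
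\smallskip

\noindent\emph{Third case: $\Sigma_\ell\leq H$ almost everywhere, for all $\ell$.} For typical $y$ put $b_j=1/D_j(f^{-j}y)$. Then $b_0=1$, and $\Sigma_j(f^{-j}y)\leq H$ reads $b_0+\dots+b_{j-1}\leq Hb_j$. The partial sums grow at least by the factor $1+1/H$ at each step, so $b_j\geq H^{-1}(1+1/H)^{j-1}$. Choose $N$ so that this bound is at least $2$ for $j=N$. Then $\mu$ is $N$-dominated.
\end{proof}

\section{Sections}\label{s.sections}

\subsection{Definition and existence}

\begin{defi}\label{d.section}
Let $K$ be a horseshoe of $g$, and let $\kappa,c>0$ and $T\geq1$. A \emph{$(\kappa,T,c)$-section} is an open and closed subset $Z$ of $K$ such that:
\begin{enumerate}
\item for some constant $C$, every orbit segment of length $t$ in $K$ visits $Z$ at least $ct-C$ times;
\item each $y\in Z$ has first return time $\tau(y)\geq T$, and $B_y=Dg^{\tau(y)}(y)$ satisfies
$$\max\big\{1,\|B_y|_{E^s_y}\|\big\}\leq\kappa\; m(B_y|_{E^u_y}).$$
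\end{enumerate}
\end{defi}

The following theorem is proved in \S\ref{s.construction}. What matters is the order of the quantifiers: the frequency $c$ does not depend on the loss $\theta$.

\begin{teo}\label{t.section}
Let $f$ be $C^2$, let $\mu$ be ergodic with positive entropy, and let $Y$ be a set of regular points with $\mu(Y)>0$. Given $\kappa>0$ and $T\geq1$, there is $c>0$ with the following property. For every $\theta>0$ and every neighborhood $\cW$ of $f$, some $C^2$ diffeomorphism $g\in\cW$ has a horseshoe $K$ with a $(\kappa,T,c)$-section $Z$ such that:
\begin{itemize}
\item $\htop(g|_K)>h_\mu(f)-\theta$;
\item the frame of each point of $Z$ is $\theta$-close to the frame of a point of $Y$.
\end{itemize}
\end{teo}

Forgetting the section and using the variational principle, one gets:

\begin{cor}\label{c.horseshoe}
If $f$ is $C^2$ and $\htop(f)>s\geq0$, then every neighborhood of $f$ contains a diffeomorphism with a horseshoe of entropy larger than $s$.
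\end{cor}

\subsection{A criterion for entropy increase}
The next result is proved in \S\ref{s.doubling}.

\begin{prop}\label{p.doubling}
Assume that $f$ has a $\sigma$-fold at $z$. Then there are $\kappa,\eta>0$, $T\geq1$ and a neighborhood $\cW$ of $f$ with the following property. Let $g\in\cW$ be $C^2$, and let $K$ be a horseshoe of $g$ with a $(\kappa,T,c)$-section whose frames are $\eta$-close to $(z,E_z,F_z)$. Then there is a $\sigma$-small $C^2$ map $\psi$ such that
$$\htop(g\circ\psi)\geq\htop(g|_K)+c/2.$$
\end{prop}

\section{Proof of the main results}\label{s.main}

\subsection{Proof of Theorem C}
Choose $\sigma\in(0,1)$ and a neighborhood $\cV$ of $f_0$ such that $g\circ\psi\in\cU$ whenever $g\in\cV$ and $\psi$ is $\sigma$-small. Let $N$ be given by Proposition \ref{p.fold}. Let $f\in\cV$ be $C^2$, and assume that $\mu$ is not $N$-dominated.

Almost every frame lies in the support of the distribution of frames. So there is a $\sigma$-fold at a point $z$ whose frame lies in this support. Take $\kappa,\eta,T,\cW$ from Proposition \ref{p.doubling}. The set $Y$ of regular points whose frame is $\eta/2$-close to that of $z$ has positive measure. Theorem \ref{t.section} gives $c>0$. We apply it with $\theta<\min\{\eta/2,c/2\}$ and the neighborhood $\cW\cap\cV$, and obtain $g$, $K$ and $Z$. By Proposition \ref{p.doubling} there is a $C^2$ diffeomorphism $g\circ\psi\in\cU$ with
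$$\htop(g\circ\psi)>h_\mu(f)-\theta+c/2>h_\mu(f).$$
Corollary \ref{c.horseshoe}, applied to $g\circ\psi$, gives the required horseshoe. \qed

\subsection{Proof of Theorems A and B}
Both use the following statement.

\begin{prop}\label{p.plateau}
Let $\cU\subset\Diff^1(M)$ be open and $s>0$. Assume that the $C^\infty$ diffeomorphisms in $\cU$ have entropy at least $s$, and that no diffeomorphism in $\cU$ has a horseshoe of entropy larger than $s$. Then every $f\in\cU$ has an invariant measure of entropy at least $s$ whose support has a dominated splitting.
\end{prop}

\begin{proof}
Apply Theorem C to $f$ and $\cU$, and take $C^\infty$ diffeomorphisms $g_j\in\cU\cap\cV$ converging to $f$. By Newhouse's theorem $g_j$ has an ergodic measure $\mu_j$ of entropy at least $s$. The second alternative of Theorem C is excluded, so all the $\mu_j$ are $N$-dominated. Proposition \ref{p.usc} applies to a convergent subsequence.
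\end{proof}

Let $\cC$ be a connected component of $\Diff^1(M)$; it is open. Let $s$ be the infimum of $\htop$ over its $C^\infty$ elements. By Yomdin's theorem, $s\geq\log\spr(f_*)$ for $f\in\cC$. We show that $\htop\geq s$ on an open and dense subset of $\cC$, and we may assume $s>0$.

Let $\cO_h\subset\cC$ be the open set of diffeomorphisms with a horseshoe of entropy larger than $s$, and let $\cO_d=\cC\setminus\overline{\cO_h}$. Their union is open and dense in $\cC$. On $\cO_h$ the entropy exceeds $s$. On $\cO_d$ it is at least $s$, by Proposition \ref{p.plateau}. This proves Theorem A and Remark \ref{r.intro}(b).

If $\htop=s>0$ on an open set $\cU$, then Proposition \ref{p.plateau} applies to $\cU$ and gives a measure $\mu$ of maximal entropy. Almost all its ergodic components have maximal entropy and are supported in the support of $\mu$. This proves Theorem B. \qed

\subsection{Proof of Corollary D}
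We use \cite[Theorem B]{PS}. It concerns a compact invariant set of a $C^2$ surface diffeomorphism which has a dominated splitting and whose periodic points are hyperbolic saddles. Such a set is the union of a hyperbolic set and finitely many periodic circles whose return maps are conjugate to irrational rotations.

The $C^\infty$ diffeomorphisms whose periodic points are all hyperbolic are dense in $\cU$. For one of them, let $\mu$ be given by Theorem B. It has no atom, so its support contains no sink or source. It has positive entropy, so it gives no mass to the circles. Hence it is carried by a hyperbolic set, which has entropy $s$ and persists under perturbation. \qed

\section{Doubling along a section}\label{s.doubling}

Here we prove Proposition \ref{p.doubling}. Fix a $\sigma$-fold at $z$ and put $V=T_zM$. Note that $|\Psi_a(w)-w|\leq C_0:=|v_1|+|v_2|$.

\subsection{Folding a graph}
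Given a splitting $V=E'\oplus F'$, an \emph{$(R,\alpha)$-graph} is the graph of a $C^1$ map from $\{w\in F':|w|\leq R\}$ to $E'$ whose derivative has norm at most $\alpha$. It need not pass near the origin. Fix $R>1+\|\Pi_z\|C_0$.

\begin{lema}\label{l.graph}
There is $\alpha\in(0,1)$ such that, for every phase $a$ and every splitting $\alpha$-close to $E_z\oplus F_z$, each $(R,\alpha)$-graph contains two subsets, at distance at least $\alpha$ from each other, which $\Psi_a$ maps onto $(\alpha,1/\alpha)$-graphs.
\end{lema}

\begin{proof}
By \eqref{e.phase} we may translate along $E'$ and assume that the graph is given by a map $\phi$ with $\phi(0)=0$. Fix a phase $a^0$. The map $\Pi_z\Psi_{a^0}|_{F_z}$ has two non-degenerate zeros, of norm less than $R-1$. Let $\Pi'$ be the projection onto $F'$ along $E'$, and use it to identify $F_z$ with $F'$. When $\alpha$ is small and $a$ is close to $a^0$, the map $w\mapsto\Pi'\Psi_a(w+\phi(w))$ is $C^1$-close to $\Pi_z\Psi_{a^0}|_{F_z}$. By the inverse function theorem it has two inverse branches on a ball of fixed radius around $0$, with bounded derivatives and with images a fixed distance apart. This proves the statement for $a$ near $a^0$ and all small $\alpha$. We conclude by compactness of the set of phases.
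\end{proof}

\subsection{The perturbation}
Put $\kappa=\alpha^2/(4R)$ and $T=\ell+1$. We identify a neighborhood of $z$ with a neighborhood of $0$ in $V$ by $\exp_z$. Choose $\eta$ and $\cW$ so small that, for $g$, $K$ and a section $Z$ as in the proposition:
\begin{itemize}
\item the splittings $E^s_y\oplus E^u_y$, $y\in Z$, are $\alpha$-close to $E_z\oplus F_z$ in the chart;
\item Definition \ref{d.section}(ii) holds in the norm of $V$, with $2\kappa$ in place of $\kappa$;
\item the strict inequalities of Definition \ref{d.fold}(i) hold for $g$ at all points of a neighborhood of $Z$, where $v_i$ and $\xi_i$ are extended as constants in the chart.
\end{itemize}

Since $Z$ is open and closed in $K$ and $\tau>\ell$, it has an arbitrarily small open neighborhood $U$ such that $\overline U\cap K=Z$ and $\overline U,\dots,g^\ell(\overline U)$ are disjoint. Let $\chi\colon U\to[0,1]$ be smooth, compactly supported, and equal to $1$ near $Z$. For small $r>0$ and $1\leq k\leq\ell$, define on $U$
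$$\phi_0(p)=p+r\chi(p)\sin(\xi_1(p)/r)\,v_1,\qquad\phi_k(p)=p+q_kr\chi(p)\sin(\xi_2(p)/r)\,v_2.$$
Let $\psi=g^k\circ\phi_k\circ g^{-k}$ on $g^k(U)$ for $0\leq k\leq\ell$, and $\psi=\Id$ elsewhere. As $r\to0$, the map $\psi$ tends uniformly to the identity, and for $k\geq1$,
$$D\psi(g^kp)=\Id+q_k\chi(p)\cos(\xi_2(p)/r)\,(Dg^kv_2)\otimes(\xi_2\circ Dg^{-k})+o(1).$$
The analogous formula holds for $k=0$. So $\psi$ is $\sigma$-small when $r$ is small. Put $\tilde g=g\circ\psi$.

The return time $\tau$ is bounded and locally constant. Before its return, the orbit of $y\in Z$ meets $g^k(\overline U)$ only at time $k$. Where $\chi=1$, the relations $\xi_2(v_2)=0$ and $\sum q_k=1$ give $\phi_\ell\circ\dots\circ\phi_0(p)=r\Psi_0(p/r)$. Given any radius $W$, it follows from \eqref{e.phase} that for small $r$, all $y\in Z$ and $|w|\leq W$,
\begin{equation}\label{e.return}
\tilde g^{\tau(y)}(y+rw)=g^{\tau(y)}(y)+r\,H_y\big(\Psi_{a(y)}(w)\big).
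\end{equation}
Here $a(y)=(\xi_1(y),\xi_2(y))/r$ and $H_y(w)=r^{-1}\big(g^{\tau(y)}(y+rw)-g^{\tau(y)}(y)\big)$. The intermediate iterates stay within $O(r)$ of the $g$-orbit of $y$. As $r\to0$, $H_y$ converges to $B_y$ in the $C^1$ topology on bounded sets, uniformly in $y$.

By the choice of $\kappa$, the image under $B_y$ of an $(\alpha,1/\alpha)$-graph for the splitting at $y$ contains a $(2R,\alpha/2)$-graph for the splitting at $g^{\tau(y)}(y)$. So for small $r$, the image under $H_y$ of an $(\alpha,1/\alpha)$-graph lying in the ball of radius $W+C_0$ contains an $(R,\alpha)$-graph.

\subsection{Counting orbits, proof of Proposition \ref{p.doubling}}
Let $y_0\in Z$ have successive returns $y_1,y_2,\dots$ under $g$. Start with the ball of radius $R$ in $E^u_{y_0}$. Lemma \ref{l.graph} and the previous paragraph turn each $(R,\alpha)$-graph at $y_i$ into two $(R,\alpha)$-graphs at $y_{i+1}$, provided that it lies in the ball of radius $W$.

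We choose $W$, independently of $r$, so that this is always the case. A point of a graph at $y_j$ is the end of a sequence $w_{i+1}=H_{y_i}\Psi_{a(y_i)}(w_i)$ whose unstable components have norm at most $R$. Take $r$ so small that $|H_y-B_y|\leq1$ on the ball of radius $W+C_0$. As long as $|w_i|\leq W$, the stable components satisfy
$$w_0^s=0,\qquad|w_{i+1}^s-B_{y_i}w_i^s|\leq C_1,$$
where $C_1$ depends neither on $r$ nor on $W$. The products of the $B_{y_i}$ contract $E^s$ exponentially. Hence the stable components are bounded by a constant $C_2$, also independent of $r$ and $W$. By induction, $W=C_2+R$ works.

After $j$ steps we have $2^j$ graphs. Choose a point in each and pull it back by \eqref{e.return}. This gives $2^j$ orbits of $\tilde g$ which stay within $O(r)$ of the $g$-orbit of $y_0$ up to its $j$-th return. Any two of them are at least $\alpha r/2$ apart at the first return where their branches differ.

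The set $K$ is a finite union of iterates of $Z$. So there is $\zeta>0$ such that the maximal cardinality $s_t$ of a $(t,3\zeta)$-separated subset of $Z$ satisfies
$$\limsup_{t\to\infty}\tfrac1t\log s_t\geq\htop(g|_K)-c/10.$$
Take $r$ so small that the distance $O(r)$ above and $\alpha r$ are less than $\zeta$. Each point of such a subset visits $Z$ at least $ct-C$ times before time $t$. We obtain a $(t,\alpha r/2)$-separated set for $\tilde g$ with at least $2^{ct-C}s_t$ elements. Therefore
$$\htop(\tilde g)\geq\htop(g|_K)-c/10+c\log2\geq\htop(g|_K)+c/2.\qed$$

\section{Construction of sections}\label{s.construction}

It remains to prove Theorem \ref{t.section}. The horseshoe is built as in Katok's theorem \cite{K}. Zero exponents are handled by two perturbations along a single orbit segment, which all the selected segments follow at their beginning and at their end. The first closes this segment, as in \cite{Pu,Ma}. The second contracts the neutral directions, as in Franks' lemma \cite{Fr}.

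\subsection{The linear closing lemma}
This is the algebraic lemma behind Pugh's closing lemma \cite{Pu}. We prove it in the form that we use.

\begin{lema}\label{l.pugh}
Let $(|\cdot|_k)_{k\geq0}$ be Euclidean norms on a finite-dimensional space $V$, and let $\nu,\eta>0$. There are a closed parallelepiped $Q$, centered at $0$ and with non-empty interior, and linear maps $P_0,\dots,P_{N-1}$ with sum $\Id$, such that for all $a,b\in Q$:
\begin{enumerate}
\item $|P_k(b-a)|_k<\nu\varrho_k$ for $k<N$, where $\varrho_k$ is the largest radius of a $|\cdot|_k$-ball centered at $0$ and contained in $Q$;
\item $a+\sum_{j<k}P_j(b-a)$ lies in the interior of $(1+\eta)Q$ for $k\leq N$.
\end{enumerate}
\end{lema}

\begin{proof}
We use induction on $\dim V$, the case $V=\{0\}$ being trivial. Let $e_k$ minimize $|\cdot|_k$ on the unit sphere of $|\cdot|_0$, and let $e$ be an accumulation point of $(e_k)$. The induction hypothesis for $V'=V/\RR e$, with the quotient norms, gives $Q'$ and $P_0',\dots,P'_{N'-1}$. For $k<N'$, let $P_k$ be the projection to $V'$, followed by $P'_k$, followed by the $|\cdot|_k$-isometric linear section $V'\to V$.

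Identify $V$ with $V'\times\RR e$ and put $Q=Q'\times[-W,W]e$. For large $W$ and $k<N'$, the radius $\varrho_k$ is at least the corresponding radius of $Q'$. The vectors $P_k(b-a)$ are bounded independently of $W$. So we can fix $W$ such that (i) holds for $k<N'$ and (ii) holds for $k\leq N'$.

Now $\Id-\sum_{k<N'}P_k=\xi(\cdot)e$ for a linear form $\xi$. Note that $\varrho_k\geq\varrho_0|e_k|_k$. Fix $J$ with $|\xi|<J\nu\varrho_0/2$ on $2Q$. Choose $J$ indices $k\geq N'$ with $e_k$ close to $e$, and let $N$ exceed all of them. Put $P_k=\xi(\cdot)e_k/J$ for these indices, and $P_k=0$ for the other $k\geq N'$. If the $e_k$ were equal to $e$, the new points in (ii) would lie on a segment ending at $b$, inside the interior of $(1+\eta)Q$. The sum $S=\sum P_k$ tends to $\Id$ as the chosen $e_k$ tend to $e$. So the maps $P_kS^{-1}$ satisfy (i) and (ii) when the $e_k$ are close enough to $e$.
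\end{proof}

\subsection{Norms and constants}\label{ss.constants}
Write $h=h_\mu(f)$, and fix $\lambda>0$ smaller than all positive exponents of $\mu$. For $a>0$, $x$ regular and $v=v^E+v^F\in T_xM$, define the Lyapunov norm
$$\|v\|_a=\max\Big\{\sum_{k\geq0}e^{-ak}|Df^kv^E|,\ \sum_{k\geq0}e^{\lambda k}|Df^{-k}v^F|\Big\}.$$
It is non-increasing in $a$, and $|v|\leq2\|v\|_a$. In this norm $Df$ expands $E$ by at most $e^a$, and $F$ by at least $e^\lambda$. Let $C_a(x)=\sup\|v\|_a/|v|$. For $a\leq\lambda$ one has $C_a(fx)\leq L(L+e^\lambda)C_a(x)$, and $\frac1n\log C_a(f^nx)\to0$ almost everywhere (see \cite{BP}).

Choose $C\geq1$ so that $Y_1=\{x\in Y:C_{\lambda/4}(x)\leq C\}$ has positive measure. Increase the integer $T$ so that $9C^2e^{-\lambda T/3}\leq\kappa$, and put
$$c=\mu(Y_1)/(2T).$$

Only now do we take $\cW$ and $\theta$. We may assume $\theta<\min\{1,h\}$. A cut-off function gives $\sigma_0>0$ with the following property.
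\begin{itemize}
\item[(P)] Consider finitely many disjoint balls $B(p,s)$ with $s<\sigma_0$, and for each an affine map $w\mapsto tw+b$ of $T_pM$ with $|t-1|\leq\sigma_0$ and $|b|\leq\sigma_0s$. Then there is a $C^\infty$ diffeomorphism $\psi$ with $f\circ\psi\in\cW$ which is the identity outside the balls and is given by the affine map on $B(p,s/2)$, in the chart $\exp_p$.
\end{itemize}
Set
$$\delta=\min\Big\{\sigma_0,\frac\lambda{10}\Big\},\quad\gamma=\frac\theta{11d+5},\quad\beta=\frac\gamma{\log L},\quad\eps=\min\Big\{\frac\lambda4,\frac\gamma4,\frac{\delta\beta}2\Big\}.$$

By \S\ref{ss.entropy}, Lemma \ref{l.separation}, the ergodic theorem and Lusin's theorem, there are $\alpha>0$, $n_0\geq1$ and a compact set $G$ of regular points with $\mu(G)>0$, as follows. The splitting and the norms $\|\cdot\|_\eps$, $\|\cdot\|_{\lambda/4}$ are continuous on $G$, and for $x\in G$ and $n\geq n_0$:
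\begin{itemize}
\item[(G1)] $C_\eps(f^tx)\leq e^{\eps n}$ for $0\leq t\leq n$;
\item[(G2)] the points $x,fx,\dots,f^nx$ are at mutual distance at least $e^{-\gamma n}$;
\item[(G3)] $\mu(B_n(x,\alpha))\leq e^{-(h-\gamma)n}$;
\item[(G4)] $f^tx\in Y_1$ for at least $\frac23\mu(Y_1)n$ times $0\leq t<n$.
\end{itemize}

\subsection{Choice of the orbit segments}
We select returns as in the ergodic closing lemma (compare \cite[\S4.1]{C}). By the Besicovitch differentiation theorem, there is a non-periodic $\mu$-density point $z$ of $G$ with $\mu(B(z,\rho))/\rho^{d+1}\to\infty$ as $\rho\to0$. Fix $\eta>0$ with $(1+3\eta)^{d+1}\leq5/4$. Apply Lemma \ref{l.pugh} to the norms $|Df^k(z)\,\cdot|$ on $T_zM$, with $\nu=\sigma_0\eta/4$. In the rest of this section $N$ is the integer that it provides. Put $Q_\rho=\exp_z(\rho Q)$ for $\rho$ less than a small $\rho_0$.

The function $\rho\mapsto\mu(Q_\rho)/\rho^{d+1}$ is upper semicontinuous and tends to infinity at $0$. So there are arbitrarily small $\rho$ at which it attains its maximum over $[\rho,\rho_0]$. For these,
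$$\mu(Q_{t\rho})\leq t^{d+1}\mu(Q_\rho)\qquad\text{for }1\leq t\leq\rho_0/\rho.$$
From now on $\rho\to0$ along such values, and $O(\cdot)$, $o(\cdot)$ refer to this limit.

The set $\widehat Q=Q_{(1+3\eta)\rho}$ has measure at most $\frac54\mu(Q_\rho)$. Also $Q_\rho$ lies in a ball centered at $z$ of measure $O(\mu(Q_\rho))$, so $\mu(G\cap Q_\rho)\geq\frac78\mu(Q_\rho)$ for small $\rho$. The first return map to $\widehat Q$ preserves $\mu$. Hence the points of $G\cap Q_\rho$ whose first return to $\widehat Q$ lies in $G\cap Q_\rho$ have measure at least $\frac12\mu(Q_\rho)\geq\rho^{d+1}$. For some $n$, those with return time $n$ have measure at least $\rho^{d+1}/(2n^2)$.

Since $z$ is not periodic, $n\to\infty$. By (G2), $e^{-\gamma n}=O(\rho)$, so the last measure is at least $e^{-(d+2)\gamma n}$. Partition $M$ into $O(e^{5d\gamma n})$ cells of diameter at most $e^{-5\gamma n}$. Fixing the cells of $x$ and $f^nx$ suitably, we keep a set of measure at least $e^{-(11d+3)\gamma n}$. Let $X$ be a maximal $(n,\alpha)$-separated subset of it. By (G3),
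\begin{equation}\label{e.count}
\#X\geq e^{(h-(11d+4)\gamma)n}>e^{(h-\theta)n}.
\end{equation}
Fix $x_*\in X$ and put $r=e^{-2\gamma n}$, so that $r=o(\rho)$.

\subsection{Closing and contracting}
Write $f^nx_*=\exp_z(a)$ and $x_*=\exp_z(b)$, with $a,b\in\rho Q$. For $0\leq k\leq N$ put
$$z_k=\exp_z\Big(a+\sum_{j<k}P_j(b-a)\Big),\qquad p_k=f^k(z_k).$$
Then $p_0=f^nx_*$ and $p_N=f^Nx_*$. At scale $\rho$, the map $f^k\circ\exp_z$ distorts the norm $|\cdot|_k$ by a factor $1+o(1)$. So the balls $U_k=B(p_k,\eta\rho\varrho_k/2)$, $0\leq k<N$, satisfy
$$U_k\subset f^k(Q_{(1+2\eta)\rho}),\qquad d(p_k,f^kz_{k+1})\leq2\nu\rho\varrho_k=\sigma_0\,\eta\rho\varrho_k/2.$$
They are disjoint because $z$ is not periodic. Moreover,
\begin{equation}\label{e.avoid}
B(f^tx,r)\cap U_k=\emptyset\qquad\text{for }x\in X,\ N\leq t<n,\ 0\leq k<N.
\end{equation}
Otherwise $f^{t-k}x$ would be within $L^Nr=o(\rho)$ of $Q_{(1+2\eta)\rho}$, hence in $\widehat Q$, although $0<t-k<n$.

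Put $n_1=\lceil\beta n\rceil$ and call the times $N\leq t<N+n_1$ \emph{contracting}. They are smaller than $n-1$. At these times $d(f^tx,f^tx_*)\leq L^te^{-5\gamma n}=O(e^{-4\gamma n})$ for all $x\in X$. By (G2) the balls $B(f^tx_*,r)$, for $t$ contracting, are disjoint. They also avoid every $B(f^{t'}x,r)$ with $x\in X$ and $N+n_1\leq t'<n$.

Apply (P) with the translation sending $p_k$ to $f^kz_{k+1}$ in each $U_k$, and with the homothety of ratio $e^{-\delta}$ in each $B(f^tx_*,r)$, $t$ contracting. We get a $C^2$ diffeomorphism $g=f\circ\psi\in\cW$ with $g(p_k)=p_{k+1}$.

\subsection{The horseshoe}
Let $(x_j)\in X^\ZZ$. For an integer $i=jn+t$ with $0\leq t<n$, put $x=x_j$ and $V_i=T_{f^tx}M$. Let $\Phi_i\colon V_i\to M$ be the exponential map at $f^tx$ if $t\geq N$. If $t<N$, let it be the exponential map at $p_t$, which is $O(\rho)$-close to $f^tx$. Put $g_i=\Phi_{i+1}^{-1}\circ g\circ\Phi_i$ on the ball $|w|\leq r/4$.

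Let $A_i\colon V_i\to V_{i+1}$ be $Df(f^tx)$, multiplied by $e^{-\delta}$ if $t$ is contracting. For $t=n-1$ we compose it with an isomorphism $T_{f^nx_j}M\to T_{x_{j+1}}M$ which is $o(1)$-close to the identity, matches the splittings, and distorts both Lyapunov norms by $1+o(1)$. It exists because both points lie in $G\cap Q_\rho$.

We spread the contraction over the whole segment by a weight. Let $k(t)$ be the number of contracting times smaller than $t$, and put
$$\omega_t=e^{-2\eps t+2\eps n\,k(t)/n_1},\qquad\|w\|=\max\{\omega_t\|w^E\|_\eps,\ \|w^F\|_\eps\}\quad\text{on }V_i.$$
Then $\omega_0=\omega_n=1$ and $e^{-2\eps N}\leq\omega_t\leq e^{2\eps n}$. In particular $|w|=O(\|w\|)$. Since $2\eps n/n_1\leq\delta$, each $A_i$ contracts $E$ and expands $F$ by a factor at least $e^{\eps/2}$ in these norms.

We compare $g_i$ with $A_i$, first in the Riemannian norms.
\begin{itemize}
\item If $N\leq t\leq n-2$, then $Dg_i-A_i=O(r)$ since $f$ is $C^2$, and $g_i(0)=O(e^{-4\gamma n})$. On $V_{i+1}$ one has $\|w\|\leq e^{3\eps n}|w|$, by (G1).
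\item If $t<N$ or $t=n-1$, then $Dg_i-A_i=o(1)$ and $g_i(0)=O(e^{-5\gamma n})$. On $V_{i+1}$ one has $\|w\|=O(|w|)$.
\end{itemize}
Put $r'=e^{-3\gamma n}$. As $3\eps<\gamma$, in both cases we have in the new norms
\begin{equation}\label{e.errors}
\|Dg_i-A_i\|=o(1)\ \text{ on }\{\|w\|\leq r'\},\qquad\|g_i(0)\|=o(r'),
\end{equation}
uniformly in $i$ and in the sequence $(x_j)$.

Write $g_i=A_i+R_i$. A sequence $(w_i)$ satisfies $g_i(w_i)=w_{i+1}$ for all $i$ exactly when
$$w_i^E=A_{i-1}w_{i-1}^E+R_{i-1}^E(w_{i-1}),\qquad w_i^F=A_i^{-1}\big(w_{i+1}^F-R_i^F(w_i)\big).$$
By \eqref{e.errors}, the right-hand sides define a contraction of the set of sequences with $\sup\|w_i\|\leq r'$. So there is a unique solution in this set. The map $(x_j)\mapsto\Phi_0(w_0)$ is continuous, by uniqueness and compactness. It is injective, because distinct points of $X$ are $\alpha$ apart at some time $N\leq t<n$. It conjugates the shift to $g^n$ on its image $K_0$.

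We have $K_0\subset U_0$, while $g^t(K_0)$ avoids $U_0$ for $0<t<n$, by \eqref{e.avoid} and the disjointness of the $U_k$. So the union $K=\bigcup_{0\leq t<n}g^t(K_0)$ is disjoint. Only finitely many normed spaces $V_i$ occur, so \eqref{e.errors} and the cone criterion \cite[\S6.4]{KH} show that $K$ is hyperbolic, with $\dim E^u=\dim F$. Thus $K$ is a horseshoe. By \eqref{e.count} its entropy $\frac1n\log\#X$ exceeds $h-\theta$.

\subsection{The section, proof of Theorem \ref{t.section}}
The norms just used depend on $\theta$, so we return to $\|\cdot\|_{\lambda/4}$, with no weight. This norm lies between $\frac12|\cdot|$ and $\|\cdot\|_\eps$. The two estimates above therefore give $Dg_i-A_i=o(1)$ in this norm too. Here $A_i$ expands $E$ by at most $e^{\lambda/4}+o(1)$, and $F$ by at least $e^{9\lambda/10}-o(1)$. The cone criterion gives a dominated splitting over $K$ whose bundles are graphs of slope $o(1)$ over $E$ and $F$. By uniqueness it is $E^s\oplus E^u$. For small $\rho$ we obtain, in this norm,
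\begin{equation}\label{e.rates}
\|Dg|_{E^s}\|\leq e^{\lambda/3},\qquad m(Dg|_{E^u})\geq e^{2\lambda/3}.
\end{equation}

Let $x\in X$. By (G4), for large $n$ at least $\mu(Y_1)n/2$ times $N\leq t<n-T$ satisfy $f^tx\in Y_1$. Among them choose a set $I(x)$ of at least $cn$ times at mutual distance at least $T$. Let $K_x\subset K_0$ be the cylinder $\{x_0=x\}$, and define
$$Z=\bigcup_{x\in X}\ \bigcup_{t\in I(x)}g^t(K_x).$$
This set is open and closed in $K$. Its return times are at least $T$, and an orbit segment of length $t$ visits it at least $ct-2cn$ times.

At points of $Y_1$ one has $\frac12|\cdot|\leq\|\cdot\|_{\lambda/4}\leq C|\cdot|$. So for $t\in I(x)$, the frame of each $y\in g^t(K_x)$ is $o(1)$-close to the frame of $f^tx\in Y$. By \eqref{e.rates}, with $\tau=\tau(y)$ and in the Riemannian norms,
$$\|B_y|_{E^s_y}\|\leq3Ce^{\lambda\tau/3},\qquad m(B_y|_{E^u_y})\geq(3C)^{-1}e^{2\lambda\tau/3}.$$
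Since $9C^2e^{-\lambda T/3}\leq\kappa$, the set $Z$ is a $(\kappa,T,c)$-section. Taking $\rho$ small enough completes the proof. \qed

\end{document}
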